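\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\st}{\operatorname{st}}

\begin{document}

\title[Restricted projections of finite sets]{Sharp exceptional set estimates for restricted projections of finite sets, in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{restricted projections, incidences, jets, tangencies}
\subjclass[2020]{52C10, 28A78, 03C20}

\begin{abstract}
Let $\pi_\theta$ be the orthogonal projection of $\R^n$ onto the $m$-dimensional osculating space of a non-degenerate analytic curve. For all $m<n$ we determine, up to a factor $|A|^\e$, how many of these projections can map a finite set $A$ to at most $R$ points. No spacing hypothesis is made. The estimate follows from a sharp Szemer\'edi--Trotter theorem for complex algebraic curves and jets of arbitrary order.
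\end{abstract}
\maketitle

\section{Introduction}

A real analytic curve $\gamma:[0,1]\to\R^n$ is \emph{non-degenerate} if the vectors $\gamma(\theta),\dots,\gamma^{(n-1)}(\theta)$ are independent for every $\theta$. The basic example is $\gamma_\circ(\theta)=(1,\theta,\dots,\theta^{n-1})$. Fix $1\le m<n$, and let $\pi_\theta$ be the orthogonal projection onto the span of $\gamma(\theta),\dots,\gamma^{(m-1)}(\theta)$. We ask how often $\pi_\theta$ can compress a finite set.

\begin{theorem}\label{main}
Let $\e>0$, let $A\subset\R^n$ be finite with $|A|\ge2$, and let $R\le|A|^{1-\e}$. The exceptional set $E_R=\{\theta\in[0,1]:|\pi_\theta(A)|\le R\}$ satisfies
\[
|E_R|\lesssim_{\gamma,\e}|A|^\e\Big(1+\max_{m<k\le n}\big(R|A|^{-m/k}\big)^{\frac{2}{m(k-m)}}\Big).
\]
\end{theorem}

\begin{corollary}\label{three}
Let $n=3$. Up to a factor $O(|A|^\e)$, the size of $E_R$ is at most $1+R|A|^{-2/3}$ for projections to planes, and at most $1+R|A|^{-1/3}+R^2|A|^{-1}$ for projections to lines.
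\end{corollary}

The underlying incidence theorem holds over $\C$. A \emph{jet of length $m$} is a tuple $(\theta,a_0,\dots,a_{m-1})\in\C^{m+1}$. It is \emph{incident} to a plane curve if the curve has a holomorphic branch $y=X(x)$ whose Taylor series at $\theta$ begins with the coefficients $a_0,\dots,a_{m-1}$. An \emph{$n$-dimensional family} is one of the following.
\begin{itemize}
\item Algebraic case: a set of irreducible curves in $\C^2$ of bounded degree, whose coefficient vectors lie in a fixed projective variety of dimension $n$.
\item Linear case: the graphs of an $n$-dimensional space of functions holomorphic near $[0,1]$. Here we only allow jets with $\theta\in[0,1]$.
\end{itemize}

\begin{theorem}\label{jets}
Let $\cF$ be an $n$-dimensional family and $1\le m<n$. The number of incidences between $L$ curves of $\cF$ and $M$ jets of length $m$ is
\[
\lesssim_{\cF,\e}(L+M)^\e\Big(L+M+\sum_{k=m+1}^{n}L\big(ML^{-m/k}\big)^{\frac{2}{m(k-m)+2}}\Big).
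\]
\end{theorem}

Two curves share $O(1)$ jets, so we obtain a bound for rich tangencies of every order.

\begin{corollary}\label{tang}
If $r\ge\max\{2,L^\e\}$, the number of jets of length $m$ incident to at least $r$ of the $L$ curves is
\[
\lesssim_{\cF,\e}L^\e\Big(\frac Lr+\sum_{k=m+1}^nL^{1+\frac2{mk}}\,r^{-1-\frac{2}{m(k-m)}}\Big).
\]
\end{corollary}

\begin{remark}
Each value of $k$ is needed, as the grids of Elekes \cite{El} show. Take the polynomials $\sum_{i<k}a_i(T\theta)^i$ with integer coefficients $0\le a_i<UT^{k-1-i}$. There are $L=U^kT^{k(k-1)/2}$ of them. At each of the $T$ points $\theta=1/T,\dots,1$ they have only $O(L^{m/k}T^{m(k-m)/2})$ different jets of length $m$. This matches the $k$-th term of Theorem \ref{jets}, and that of Theorem \ref{main} for $\gamma_\circ$.
\end{remark}

\begin{remark}
For $n=3$ and $m=1$, Gan, Guth and Maldague \cite{GGM} proved that an $\alpha$-dimensional Borel set has projections of dimension less than $s$ for a set of $\theta$ of dimension at most $\max\{0,1+\frac{s-\alpha}2\}$. With $|A|=\delta^{-\alpha}$ and $R=\delta^{-s}$, Corollary \ref{three} has the smaller exponent $\max\{0,2s-\alpha,s-\frac\alpha3\}$. Our theorems concern finite sets, and we do not prove their analogues for Hausdorff dimension. The constants we obtain are ineffective.
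\end{remark}

\begin{remark}
For planes in $\R^3$, the Guth--Katz theorem \cite{GK} gives $|E_R|\lesssim1+R^3|A|^{-2}+R|A|^{-1/2}$. Ellenberg, Solymosi and Zahl \cite{ESZ} ($m=2$) and Zahl \cite{Z2} showed that $L$ curves of bounded degree have $O(L^{1+1/m})$ tangencies of length $m$. Corollary \ref{tang} has the optimal exponent $1+\frac2{m(m+1)}$, though it does not cover bounded $r$.

The case $m=1$ is the point--curve problem. For lines it was solved by Szemer\'edi and Trotter \cite{ST}; see \cite{To,Z1} for $\C$ and \cite{Le} for other fields. For general families the main term $M^{\frac n{2n-1}}L^{\frac{2n-2}{2n-1}}$ is due to Pach and Sharir \cite{PS} over $\R$, and to Sheffer, Szab\'o and Zahl \cite{SSZ} over $\C$. Sharir and Zahl \cite{SZ} lowered it over $\R$ to $M^{\frac{2n}{5n-4}}L^{\frac{5n-6}{5n-4}}$, extending \cite{AS,MT}, and \cite{Cut} reaches $M^{8/15}L^{37/45}$ for real circles and parabolas. (We ignore $\e$-losses here.) For $n=3$ our term is $M^{1/2}L^{5/6}$.
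\end{remark}

We close with some background. Marstrand's projection theorem \cite{Ma} was refined to an exceptional set estimate by Kaufman \cite{Ka}. The sharp planar estimate, proved by Ren and Wang \cite{RW} after work of Orponen and Shmerkin \cite{OS}, has exactly the exponents that the Szemer\'edi--Trotter theorem gives for finite sets. F\"assler and Orponen \cite{FO} posed the restricted problem. Its almost everywhere form was settled in \cite{PYZ,GGM,G6,GGW}, and fractal sets of directions are studied in \cite{GHORT,CSWZ}. Theorem \ref{main} supplies the Szemer\'edi--Trotter exponents for the restricted problem in all dimensions and ranks.

In the proof we zoom in on a typical incidence and record the entropy of each Taylor coefficient at each precision. Contact of order $k$ forces entropy into all the lower coefficients, and as we zoom in further this entropy can only pass to coefficients of still lower order. To exploit this we differentiate with respect to the scale. An arbitrary finite set has no preferred unit of scale, and we produce one from Freiman's theorem.

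The boxes adapted to the osculating flag are those of \cite{GGW}, and our entropy functions are multiparameter versions of the branching functions used in \cite{OS,RW}. Lemma \ref{kauf} is Kaufman's argument. The one-way flow of entropy was suggested by the kinetic formulation of conservation laws \cite{LPT}. We use the pseudofinite dimension of Hrushovski \cite{Hr} as in \cite{BB}. Valuations were applied to incidences, in a different way, in \cite{BM}.

\section{Projection to a one-parameter family of osculating spaces}

We work in an elementary extension of the standard universe in which every standard object is named. We take it saturated and strongly homogeneous in a cardinal larger than the language. Fix an infinite integer $N$ and a finite \emph{base} of parameters containing $N$. The base is omitted from the notation. All implicit constants are standard.

\begin{definition}
For finite tuples $a,C$, let $H(a|C)$ be the infimum of $\st\log_N|S|$ over the hyperfinite sets $S\ni a$ definable from $C$. Put $I(a;b|C)=H(a|C)-H(a|b,C)$. We write $a\preceq C$, and say that $C$ \emph{determines} $a$, if $H(a|C)=0$.
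\end{definition}

We recall the basic properties from \cite{Hr} and \cite[Section 2]{BB}. The function $H$ is invariant under automorphisms, decreases when $C$ grows, and satisfies $H(a,b|C)=H(a|C)+H(b|a,C)$. Hence it obeys Shannon's inequalities. A definable hyperfinite set $S$ contains an element of entropy $\st\log_N|S|$. If $H(a|C)<\infty$, some automorphism fixing $C$ sends $a$ to an \emph{independent copy} $\tilde a$, meaning that $I(a;\tilde a|C)=0$. Anything determined both by $(a,C)$ and by $(\tilde a,C)$ is then determined by $C$. A tilde denotes the image under this automorphism. When we conjugate over $C$, we tacitly adjoin to $C$ the finitely many elements in the argument that $C$ determines.

A \emph{scale} is an element of the ordered real vector space $\Gamma={}^*\R/\{\text{infinitesimals}\}$. The map $v(z)=-\log_N|z|$ is a valuation on ${}^*\C$ with values in $\Gamma$. Given one scale $y$, we may require an independent copy to satisfy $\tilde y\ge y$, by inverting the automorphism if necessary.

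The first lemma lets us round a number without revealing the precision.

\begin{lemma}\label{round}
Let $x\in{}^*\C$ with $H(x)<\infty$. For each scale $y$, the ball $\{z:v(z-x)\ge y\}$ contains a number $[x]_y$ that is determined by every point of the ball. For each $\e>0$ there is a finite set of scales such that $H([x]_{y'}|[x]_y)\le\e$ whenever $[y,y']$ avoids that set.
\end{lemma}

\begin{proof}
We treat real and imaginary parts separately. Let $x$ lie in a definable set $S=\{s_1<s_2<\cdots\}$ of size $N^{O(1)}$. The \emph{height} of $s_l$ is the exponent of $2$ in $l$. Let $s(r)$ be the highest element of $S\cap[x-r,x+r]$, and let $\kappa(r)\log_2N$ be its height. If $r'\le r$, this interval contains at most $2N^{\kappa(r)-\kappa(r')}$ elements of the same height as $s(r')$. So from any $z$ in the interval we can specify $s(r')$ by its height and its position relative to $z$, and
\[
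H(s(r')|z)\le\st(\kappa(r)-\kappa(r')).
\]
By saturation, $\st\kappa$ attains its maximum on $\{r:v(r)=y\}$ at some $r$. Put $[x]_y=s(r)$. For the last claim, take the valuations of the radii at which $\kappa$ crosses a multiple of $\e/2$.
\end{proof}

To know $x$ \emph{to precision $y$} will mean to determine $[x]_y$.

The second lemma concerns standard functions. Recall that $h$ is submodular if $h(x\vee x')+h(x\wedge x')\le h(x)+h(x')$. Put $\ell(\tau,y)=(y-i\tau)_{0\le i\le d}$ and $\mathbf 1=(1,\dots,1)$.

\begin{lemma}\label{diff}
Let $h:\R^{d+1}\to\R$ be bounded, nondecreasing and submodular. For all but countably many $\tau$ the following hold, with $\ell=\ell(\tau,y)$.
\begin{enumerate}
\item[(a)] $h$ is differentiable at $\ell$ for almost every $y$.
\item[(b)] $\int\big[\sum_i(h(\ell+\eta e_i)-h(\ell))-(h(\ell+\eta\mathbf 1)-h(\ell))\big]\,dy=o(\eta)$ as $\eta\downarrow0$.
\end{enumerate}
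\end{lemma}

\begin{proof}
Let $\phi(x)=\int(h(x+y\mathbf 1)-h(y\mathbf 1))\,dy$. This function is nondecreasing and has constant slope along $\mathbf 1$, so it is Lipschitz. It is also submodular. The Hessian of a mollification of $\phi$ has nonpositive off-diagonal entries and zero row sums, so $\phi$ is convex (compare \cite{Mu}). Thus, for all but countably many $\tau$, the restriction of $\phi$ to the plane of arithmetic progressions is differentiable at $x_0=\ell(\tau,0)$.

Let $\psi$ be the directional derivative of $\phi$ at $x_0$ minus a subgradient. It is nonnegative, sublinear and submodular, and it vanishes on progressions. For a progression $x$ we get $\psi(x\vee0)+\psi(x\wedge0)\le0$. So $\psi$ vanishes at the vectors $\pm((i-k)_+)_i$ with $-1\le k<d$. These span $\R^{d+1}$, so $\psi=0$. Hence $\phi$ is differentiable at $x_0$, which gives (b).

For (a), let $U^\pm_{i,y}(u)$ be the value of $h$ at the point whose $i$-th coordinate is $u-i\tau$ and whose other coordinates are those of $\ell(\tau,y\mp2\eta)$. The function $U^+_{i,y}-U^-_{i,y}$ is nondecreasing. Its increment over $[y,y+\eta]$ has integral $o(\eta)$ in $y$, because $\phi$ is differentiable at $x_0$. Let $y$ run over a grid of spacing $\eta$, and put $q_i^\pm=(U_{i,y}^\pm)'$ on $(y,y+\eta)$. For suitable grids, $q^+-q^-\to0$ in $L^1$, hence almost everywhere along a sequence $\eta\to0$.

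If $|x|<\eta$, then $h(\ell(\tau,u)+x)-h(\ell(\tau,u))$ is a sum of $d+1$ increments in single coordinates. Each lies between the corresponding increments of $U^-_{i,y}$ and $U^+_{i,y}$. For almost every $u$ the sum is therefore $q^-(u)\cdot x+O(|q^+(u)-q^-(u)||x|)+o(|x|)$. Letting $\eta\to0$ proves (a).
\end{proof}

Most of the paper is spent on the following statement. Put
\[
w_k=1+\sum_{i<m}(k-i).
\]

\begin{theorem}\label{entropy}
Let $p$ be a jet of length $m$ incident to $X\in{}^*\cF$. Suppose that $H(X,p)<\infty$ and $t:=H(p|X)>0$. Then
\[
H(X|p)\le\frac1m\sum_{k=m}^{n-1}\big(H(p)-w_kt\big)_+.
\]
\end{theorem}

\subsection{From entropy to counting}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{jets}]
Identify $x\in\R^n$ with the function $x\cdot\gamma$. Then $\pi_\theta(x)$ carries the same information as its jet of length $m$ at $\theta$. A nonzero function of this form has $O(1)$ zeros, so $|E_R|\lesssim|A|^2$. We have $|A|$ curves, at most $R|E_R|$ jets, and $|A||E_R|$ incidences. Apply Theorem \ref{jets} with a much smaller $\e$. The term $M$ can dominate only if $|A|\lesssim1$, and the other terms give the claim.
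\end{proof}

\begin{proof}[Proof of Theorem \ref{jets} assuming Theorem \ref{entropy}]
If the bound fails for some $\e$, it fails with an infinite constant for a hyperfinite configuration. Put this configuration in the base and let $N=L+M$. Choose an incident pair $(X,p)$ of maximal entropy, and write $a=H(X)$, $b=H(p)$. The number of incidences is $N^{a+t+o(1)}$, and both $t$ and $H(X|p)=a+t-b$ are at least $\e$.

The positive terms in Theorem \ref{entropy} are those with indices $m,\dots,k-1$, for some $k$ with $m<k\le n$. Since $w_m+\dots+w_{k-1}=(k-m)(1+mk/2)$, the theorem gives
\[
a+t\le a+\frac{2(b-ma/k)}{m(k-m)+2}.
\]
The right side increases with $a\le\st\log_NL$ and with $b\le\st\log_NM$. This contradicts the failure of the bound.
\end{proof}

\subsection{Times, cells and bundles}

Let $X,p$ be as in Theorem \ref{entropy}, and let $\theta$ be the abscissa of $p$. We may assume $H(X|p)>0$. Note that $t=H(\theta|X)$. An algebraic curve is an unramified cover of the $x$-axis outside $O(1)$ \emph{singular} abscissae. In the linear case there are none. Since $t>0$, the point $\theta$ is not singular, and we also write $X$ for the branch through $p$.

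Write $G_i(c)=G^{(i)}(c)/i!$. If $G$ is a difference of two branches, then each $G^{(i)}$ is constant or takes every value $O_i(1)$ times. This follows from B\'ezout's theorem in the algebraic case. In the linear case it follows from Hurwitz's theorem and compactness, on a smaller neighbourhood of $[0,1]$. We use it through Cartwright's theorem \cite[Theorem 2.3]{Ha}: if $f$ is holomorphic on the unit disc and takes every value at most $q$ times, then
\begin{equation}\label{cart}
\max_{|z|\le1/2}|f|\lesssim_q\max_{i\le q}|f_i(0)|.
\end{equation}

We first show that the abscissae on a curve cannot be lacunary.

\begin{lemma}\label{lac}
If $c\preceq\theta$ and $c\ne\theta$, then $\kappa=\lfloor\log_2|\theta-c|\rfloor$ is determined by $(X,c)$.
\end{lemma}

\begin{proof}
Suppose that $H(\kappa|X,c)=3\eta>0$. Then no singular abscissa is at distance $\sim|\theta-c|$ from $c$, and in the linear case $\theta-c$ is infinitesimal. So for some standard $e$, with $\zeta_0^e=\theta-c$, there is an expansion $X(c+\zeta^e)=\sum_ib_i(X)\zeta^i$ on $\frac12<|\zeta/\zeta_0|<2$. Given $(X,c)$, there are finitely many possibilities for this series.

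As $H(X|p)>0$, there is an infinite indiscernible sequence of distinct conjugates of $X$ over $(p,c,\zeta_0)$. Let $G$ be the difference of the series of two terms $Y,Y'$. Regard it as a function of $\zeta/\zeta_0$, normalized to have maximum modulus $1$ on the unit circle. Then $G$ is bounded near the circle. Otherwise we could use \eqref{cart} on a disc centred on the circle, renormalize, and take standard parts, obtaining a nonzero holomorphic function that vanishes on an arc. So the standard part of $G$ on the circle is continuous and nonzero, and it vanishes at $1$. It therefore has two nonzero Fourier coefficients. That is, for some standard $i\ne j$,
\begin{equation}\label{tie}
|b_i(Y)-b_i(Y')||\zeta_0|^i\sim|b_j(Y)-b_j(Y')||\zeta_0|^j\ne0.
\end{equation}
By indiscernibility, $i$, $j$ and the constants are the same for all pairs.

All the $b_i(Y)$ and $b_j(Y)$ lie in one set $S$ of size $N^{O(1)}$, definable from $c$. Let $S(x,r)$ be the number of points of $S$ within distance $r$ of $x$. Call $r$ a \emph{gap} for $x\in S$ if $S(x,3r)>N^\eta S(x,r/3)$. The gaps for $x$ lie in $O(1)$ dyadic ranges. If $r=|x-x'|$ is not a gap for $x'$, then
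\[
S(x,2r)\ge S(x,r/3)+S(x',r/3)\ge(1+N^{-\eta})S(x,r/3),
\]
and hence $H(\lfloor\log_2r\rfloor\,|\,x,c)\le\eta$.

Since $H(\kappa|Y,c)=3\eta$, one of the two distances in \eqref{tie} must be a gap for the corresponding coefficient of $Y'$. So for every $Y'$, the distances from $b_i(Y')$ to the other $b_i(Y)$ lie in $O(1)$ dyadic ranges. This is impossible for infinitely many distinct points in the plane. Indeed, start from a large finite subset, and pass repeatedly to a fixed proportion of it with at most an eighth of the diameter. A surviving point sees a new dyadic distance at each step.
\end{proof}

\begin{definition}
Put $g(\tau)=H([\theta]_\tau|X)$. A scale $\tau$ is a \emph{time} if there is a pair $D_\tau=(c_\tau,r_\tau)$ with $v(c_\tau-\theta)\ge\tau=v(r_\tau)$, such that $D_\tau\preceq(X,[\theta]_\tau)$ and $D_\tau\preceq[\theta]_{\tau'}$ for all $\tau'>\tau$.
\end{definition}

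We think of $D_\tau$ as a disc around $\theta$. For times $\tau<\tau'$ we have $D_\tau\preceq D_{\tau'}\preceq\theta$ and $g(\tau)=H(D_\tau|X)$. If $r\preceq D_\tau$ and $v(r)>\tau$, then $v(r)$ is a time, with disc $([\theta]_{v(r)},r)$.

\begin{lemma}\label{dense}
The values of $g$ at times are dense in $[0,t]$.
\end{lemma}

\begin{proof}
Suppose $g(\tau)<t$. Let $c=[\theta]_\tau$ and let $\kappa$ be as in Lemma \ref{lac}. Then $v(\theta-c)\ge\tau$ is a time, with disc $(c,2^\kappa)$, at which $g$ takes the value $g(\tau)$. Subdividing this disc gives $g(\tau+\e)\le g(\tau)+2\e$ for real $\e>0$. The function $g$ is monotone and takes the values $0$ and $t$. By this inequality and the last claim of Lemma \ref{round}, its range omits no interval.
\end{proof}

Fix a time $\tau_0$ with $g(\tau_0)$ positive and small. No singular abscissa $z$ has $v(z-\theta)\ge\tau_0$, and in the linear case $\tau_0>0$. So $X$ is holomorphic on the disc with centre $c_{\tau_0}$ and radius $N^\eta r_{\tau_0}$, for some real $\eta>0$. We add $D_{\tau_0}$ to the base and rescale this disc to the unit disc. This preserves $H(X|p)$, does not increase $H(p)$, and decreases $t$ by an arbitrarily small amount. It therefore suffices to prove Theorem \ref{entropy} in the new setting. Now $\tau_0>0$ and $g(\tau_0)=0$, and we only use times $\tau\ge\tau_0$.

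Let $\cS\ni X$ be a definable set of $N^{O(1)}$ branches on the unit disc, and let $G$ be a difference of two of them. By \eqref{cart} there is a standard $d\ge n$ such that $|G_l(c)|\le C^l\max_{i\le l'\le d}|G_{l'}(c)|$ whenever $i\le n$, $l>d$ and $|c|\le\frac12$. Hence, if $v(c-\theta)\ge\tau$ and $i\le n$, the scale
\[
v_\tau(G^{(i)}):=\min_{i\le l\le d}\big(v(G_l(c))+(l-i)\tau\big)
\]
is the valuation of $\max_{|z-c|\le r}|G^{(i)}|$ for any $r$ with $v(r)=\tau$. In particular it does not depend on $c$. Also, by \eqref{cart} and Rouch\'e's theorem, for $i<j\le d$,
\begin{equation}\label{zero}
v(G_i(c))>v(G_j(c))+(j-i)\tau\quad\Longrightarrow\quad[\theta]_\tau\preceq G,
\end{equation}
because one of the $O(1)$ zeros $z$ of $G^{(i)}$ then satisfies $v(z-c)\ge\tau$.

\begin{definition}
For a time $\tau$ and $i\le n$, define the \emph{cells}
\[
R_i(\tau,x)=\Big(D_\tau,\ \big([X_l(c_\tau)]_{x-(l-i)\tau}\big)_{i\le l\le d}\Big),\qquad Q(\tau,y)=R_0(\tau,y).
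\]
\end{definition}

Together with $D_\tau$, any $Y\in\cS$ with $v_\tau((X-Y)^{(i)})\ge x$ determines $R_i(\tau,x)$. Conversely, $R_i(\tau,x)$ determines one such $Y$: choose the element of $\cS$ whose coefficients, weighted by $r_\tau^l$, are closest to the rounded ones. We say that this $Y$ \emph{represents} the cell. It follows that we may replace $c_\tau$ by any known point $c$ with $v(c-\theta)\ge\tau$. It also follows that for $\tau\le\tau'$,
\begin{equation}\label{nest}
R_i(\tau',x)\preceq(R_i(\tau,x),D_{\tau'}),\qquad Q(\tau,y)\preceq Q(\tau',y+d(\tau'-\tau)).
\end{equation}
Finally, let $\rho\ge\tau+\sigma$ be a time, with $\sigma\ge0$. Applying the mean value inequality to $(X-Y)^{(l)}$, we see that
\begin{equation}\label{move}
\text{given }(\theta,Q(\tau,y)),\ \ [X_l(c_\rho)]_{y-l\tau+\sigma}\text{ and }[X_l(\theta)]_{y-l\tau+\sigma}\text{ determine each other.}
\end{equation}

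\begin{definition}
A \emph{bundle} is a tuple $B$ of finite entropy that contains $p$ and has $H(X|B)>0$. Put
\[
\beta_i(z)=H([X_i(\theta)]_z|B),\qquad\cZ_i=\{z:\beta_i(z)=0\},\qquad\cE(\tau)=\bigcap_{i\le d}(\cZ_i+i\tau).
\]
The \emph{order} $j(\tau)$ of $B$ is the least $j$ with $\cE(\tau)=\cZ_j+j\tau$.
\end{definition}

The $\cZ_i$ are initial segments of $\Gamma$, so the order exists. It is nonincreasing in $\tau$, since an inclusion $\cZ_j+j\tau\subset\cZ_i+i\tau$ with $i>j$ persists when $\tau$ grows. At a time $\tau$ we have $\cE(\tau)=\{y:Q(\tau,y)\preceq B\}\ne\Gamma$. Since $\cZ_i=\Gamma$ for $i<m$,
\begin{equation}\label{speed}
j(\tau)\ge m,\qquad\cE(\tau)+m(\tau'-\tau)\subset\cE(\tau')\quad(\tau\le\tau').
\end{equation}

A monotone function is \emph{carried} by some intervals if it is constant on every interval that misses their interiors.

\begin{lemma}\label{narrow}
Let $B$ be a bundle, and let $\tau<\tau'\le\tau+\sigma$ be times with $u=g(\tau')-g(\tau)>0$. Then $y\mapsto H(Q(\tau,y)|B)$ is carried by $O(1/u)$ intervals of length $\sigma$.
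\end{lemma}

\begin{proof}
Let $Y\ne X$ be conjugate to $X$ over $B$, and put $x=v_\tau(X-Y)$. Let $F$ represent $Q(\tau,x+(d+1)\sigma)$ and put $G=F-Y$. Since $X(\theta)=Y(\theta)$, we have $v(G(\theta))>x+d\sigma\ge v_{\tau'}(G)$. So \eqref{zero} gives $[\theta]_{\tau'}\preceq(F,Y)$, and
\[
u=H([\theta]_{\tau'}|Y,D_\tau)\le H(F|Y,D_\tau)\le H\big(Q(\tau,x+(d+1)\sigma)\,\big|\,Q(\tau,x)\big).
\]
Over disjoint intervals of scales, such increments sum to at most $H(X)$. Hence all the possible $x$ lie in $O(1/u)$ intervals of length $\sigma$.

Now suppose that $Q(\tau,y')\not\preceq(B,Q(\tau,y))$. Take an independent copy $\tilde X$ over $(B,Q(\tau,y))$ with $\tilde y\ge y$. Then $v_\tau(X-\tilde X)\ge y$, and independence gives $v_\tau(X-\tilde X)<y'$. So $[y,y']$ contains a possible $x$.
\end{proof}

\begin{definition}
A \emph{chart} is a family of times $\tau_*+u\Lambda$, with $u$ in a real interval $(0,u_1)$, on which $g$ is a Lipschitz function of $u$. Here $\tau_*$ is a time and $\Lambda>0$ is its distance from an earlier time.

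The chart is \emph{regular} for a bundle $B$ if the order has a constant value $j$ on it, and there are $z_*\in\Gamma$ and a real $u_2>0$ with the following properties. The function $u\mapsto\beta_j(z_*+u\Lambda)$ is Lipschitz on $[0,u_2]$ and vanishes exactly at $0$. For all $z\le z_*+u_2\Lambda$ and all $\tau$ in the chart,
\begin{equation}\label{pure}
Q(\tau,z+j\tau)\preceq B_z:=(B,[X_j(\theta)]_z).
\end{equation}
\end{definition}

Given a chart and an origin $y_*\in\Gamma$, we use real coordinates. A time $\tau$ stands for $\tau_*+\tau\Lambda$, and a height $y$ for $y_*+y\Lambda$. A precision $z$ for the $i$-th coefficient stands for $y_*-i\tau_*+z\Lambda$. For $\rho$ in the chart, the function
\[
h_\rho(x)=H\big(([X_i(c_\rho)]_{x_i})_{i\le d}\,\big|\,D_\rho\big),\qquad x\in\R^{d+1},
\]
is bounded, nondecreasing and submodular. For $\tau\le\rho$, the point $\ell(\tau,y)$ corresponds to $Q(\tau,y)$. Call $\tau$ \emph{typical} if $g'(\tau)$ exists, $H(D_\rho|D_\tau)\to0$ as $\rho\downarrow\tau$, and the conclusions of Lemma \ref{diff} hold for $h_\rho$ for every rational $\rho$. Almost every $\tau$ is typical.

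\subsection{Proof of Theorem \ref{entropy}}

We need two tools. The first says that contact of high order uses up a definite amount of the entropy of the jet.

\begin{theorem}[contact estimate]\label{contact}
Let $\tau_1$ be a time with $g(\tau_1)>0$, and let $B$ be a bundle of order $k$ at $\tau_1$. Then $k<n$, and for every $y\notin\cE(\tau_1)$,
\[
H(p|Q(\tau_1,y))\le H(p)-w_k\,g(\tau_1).
\]
\end{theorem}

\begin{theorem}[existence of charts]\label{charts}
Let $B$ be a bundle, $\tau_1$ a time and $\e>0$. There are finitely many charts, regular for $B$ and lying in disjoint subintervals of $[\tau_0,\tau_1]$, on which $g$ increases by at least $g(\tau_1)-\e$ in total.
\end{theorem}

These are proved in the next two subsections.

\begin{proof}[Proof of Theorem \ref{entropy} assuming Theorems \ref{contact} and \ref{charts}]
Fix $0<\e<t$. By Theorem \ref{charts} for $B=p$, there is a chart in which $g'>0$ and $g>t-\e$ on a set of positive measure. By Lemma \ref{narrow} and \eqref{nest}, there are finitely many origins $y_*$, no two within $O(\Lambda)$, with the following property. At every time $\tau$ of the chart, the increments of $H(Q(\tau,y)|p)$ along the corresponding copies of $\R$ add up to $H(X|p)$. The choices below are made for all these copies, and sums over $y$ run over all of them.

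Write $f_i(z)=H([X_i(c_\rho)]_z)$. Choose a typical $\tau$ with $g'(\tau)>0$ and $g(\tau)>t-\e$. By avoiding a countable set, we arrange that for every rational $\rho$ the functions $f_0$ and $f_1(\cdot-\tau)$ have no common discontinuity. Fix a rational $\rho>\tau$ with $H(D_\rho|D_\tau)\le\e$. Let $y$ run over a grid of spacing $\eta<\rho-\tau$, and put
\begin{gather*}
C=(Q(\tau,y),D_\rho),\qquad Z_i=[X_i(c_\rho)]_{y-i\tau+\eta},\qquad\Delta_i=H(Z_i|C),\\
e'=\sum_{i\le d}\Delta_i-H(Z_0,\dots,Z_d|C),\qquad e''=I\big(Q(\tau,y+\eta);D_\rho\,\big|\,Q(\tau,y)\big).
\end{gather*}
The chain rule gives $\sum_ye''\le\e$. By Lemma \ref{diff}(b) and the choice of $\tau$, we can take $\eta$ and the grid so that $\sum_ye'\le\e$, so that $\min\{\Delta_0,\Delta_1\}\le\e$ for every $y$, and so that each $f_i$ is continuous at the points $y-i\tau$. Put $e=e'+e''$. We claim that
\begin{equation}\label{mono}
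\Delta_{i+1}\le\Delta_i+e\qquad(0\le i\le n-2).
\end{equation}

Let $F$ represent $Q(\tau,y+\eta)$, and put
\[
C'=\big(Q(\tau,y),R_{i+2}(\tau,y-(i+2)\tau+\eta)\big),\qquad U=(D_\rho,Z_i).
\]
Take an independent copy $\tilde U$ over $(F,C')$ with $\tilde y\ge y$. For every real $r>0$ we have $\tau\le v(c_\rho-\tilde c_\rho)<\tau+r$. Indeed, otherwise $(F,C')$ would determine $[\theta]_{\tau+r}$, whereas $g(\tau+r)>g(\tau)$.

Since $F$ approximates both $X$ and $\tilde X$, the pair $(U,\tilde U)$ gives $X_i$ at both $c_\rho$ and $\tilde c_\rho$ to precision $y-i\tau+\eta$. Subtract a representative of the cell $R_{i+2}$ and form the difference quotient. By Taylor's formula, $(C',U,\tilde U)$ gives $X_{i+1}(c_\rho)$ to precision $y-(i+1)\tau+\eta-r$. Letting $r\to0$ and using the continuity of $f_{i+1}$, we get $Z_{i+1}\preceq(C',U,\tilde U)$. Also $Z_{i+1}\preceq(F,U)$. Therefore
\[
\Delta_{i+1}-e'\le H(Z_{i+1}|C',U)\le I(F;\tilde U|C',U)\le I(F;U|C')\le e''+\Delta_i,
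\]
which is \eqref{mono}.

Put $b_k(y)=H(Z_k|p,C,Z_0,\dots,Z_{k-1})$. The chain rule gives
\[
H(X|p)=\sum_y\sum_{k\le d}b_k(y).
\]
By \eqref{move}, $(p,C)$ determines $Z_0,\dots,Z_{m-1}$. So $b_k=0$ for $k<m$, and the nonincreasing function $\nu(y)=H(p|Q(\tau,y),D_\rho)$ satisfies
\[
\nu(y)-\nu(y+\eta)\ge H(Z_0,\dots,Z_{m-1}|C)\ge\sum_{i<m}\Delta_i-e.
\]
With \eqref{mono}, this gives for $m\le k<n$
\begin{equation}\label{bk}
b_k(y)\le\Delta_k\le\min\Big\{\e,\ \frac{\nu(y)-\nu(y+\eta)}m\Big\}+O(e).
\end{equation}

Suppose that $b_k(y)>0$. Then $(p,C,Z_0,\dots,Z_{k-1})$ is a bundle. By \eqref{move}, the scale $y+\eta$ lies in $\cZ_i+i\tau$ for $i<k$ but not for $i=k$. So $y+\eta\notin\cE(\tau)$, and the order at $\tau$ is at least $k$. Theorem \ref{contact} gives $k<n$ and $\nu(y+\eta)\le H(p)-w_kg(\tau)$.

Now sum \eqref{bk} over the $y$ with $b_k(y)>0$. Use the bound $\e$ for the first such $y$, if there is a first one, and telescope the others. We obtain
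\[
\sum_yb_k(y)\le\frac1m\big(H(p)-w_kg(\tau)\big)_++O(\e).
\]
Sum over $m\le k<n$ and let $\e\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{contact}}

The next lemma shows that any entropy at all in one coefficient forces entropy into a lower one.

\begin{lemma}\label{kauf}
Let $\tau<\tau'\le\rho$ be times, $y<y'$, and $0\le i<j\le d$. Suppose that $z':=z+(j-i)\tau'\le y'-i\tau$, and put $T=(Q(\tau,y),D_\rho,[X_i(c_\rho)]_{z'})$. If $T$ does not determine $[X_j(c_\rho)]_z$, then
\[
g(\tau')-g(\tau)\le H\big(T\,\big|\,Q(\tau,y),D_\rho\big)+I\big(Q(\tau,y');D_\rho\,\big|\,Q(\tau,y)\big).
\]
\end{lemma}

\begin{proof}
Write $Q=Q(\tau,y)$. Let $F$ represent $Q(\tau,y')$, and take an independent copy $\tilde F$ over $T$ with $\tilde z\ge z$. The difference $G=F-\tilde F$ has $v(G_i(c_\rho))\ge z'$, and independence gives $v(G_j(c_\rho))<z$. By \eqref{zero}, $(F,\tilde F)$ determines $[\theta]_{\tau'}$. So does $T$. Hence
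\[
g(\tau')-g(\tau)\le H([\theta]_{\tau'}|F,Q)=H([\theta]_{\tau'}|\tilde F,Q)\le I(F;T|\tilde F,Q)\le I(F;T|Q).
\]
Finally, $I(F;T|Q)\le I(F;D_\rho|Q)+H(T|Q,D_\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contact} assuming Theorem \ref{charts}]
\emph{Step 1: a monotone quantity.} Call $x\in\Gamma^{m+1}$ \emph{$\tau$-stable} if $x_i-x_{i+1}\le\tau$ for $0\le i<m$, and put $Q(\tau;x)=(R_i(\tau,x_i))_{i\le m}$. Given any $c$ with $v(c-\theta)\ge\tau$, this tuple carries the same information as
\begin{equation}\label{coords}
\big(([X_i(c)]_{x_i})_{i<m},\ R_m(\tau,x_m)\big).
\end{equation}
A pair $x\le x'$ of stable vectors is a \emph{low step} if $x_m=x_m'$. Its \emph{weight} is $H(Q(\tau;x')|Q(\tau;x))$. Let $S(\tau;x)$ be the supremum of the total weight of the low steps in a finite increasing chain of $\tau$-stable vectors that are all $\le x$. Put
\[
\Sigma(\tau;x)=S(\tau;x)+H(D_\tau)-g(\tau)\ge0.
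\]
When $x=(y-i\tau)_{i\le m}$ we write $\Sigma(\tau,y)$.

By \eqref{coords} with $c=\theta$, the weight of a low step equals $I(Q(\tau;x');p|Q(\tau;x))$. The chain rule gives $S(\tau;x)\le I(Q(\tau;x);p|D_\tau)$, and hence
\begin{equation}\label{gain}
H(p|Q(\tau,y))\le H(p)-g(\tau)-\Sigma(\tau,y).
\end{equation}

Let $\tau<\tau'$. By \eqref{nest} and \eqref{coords} with $c=c_{\tau'}$, the weight of a low step at time $\tau$ exceeds its weight at time $\tau'$ by at most $I(Q(\tau;x');D_{\tau'}|Q(\tau;x))$. Along a chain these losses sum to at most
\[
I(X;D_{\tau'}|D_\tau)=\big(H(D_{\tau'})-g(\tau')\big)-\big(H(D_\tau)-g(\tau)\big).
\]
So $\Sigma(\tau;x)$ is nondecreasing in $\tau$ as well as in $x$. By \eqref{speed}, the function $\Sigma^*(\tau)=\inf_{y\notin\cE(\tau)}\Sigma(\tau,y)$ is nondecreasing too.

\emph{Step 2: the gradient in a regular chart.} Take a regular chart of order $j$, with origin $y_*=z_*+j\tau_*$. Let $\tau$ be typical with $g'(\tau)>0$. For rational $\rho>\tau$, the function $E_\rho(y)=I(Q(\tau,y);D_\rho|D_\tau)$ is nondecreasing and bounded by $H(D_\rho|D_\tau)$. By Fatou's lemma, $\liminf_{\rho\downarrow\tau}E_\rho'(y)=0$ for almost every $y$. For almost every $y$, every $h_\rho$ with $\rho$ rational is also differentiable at $\ell=\ell(\tau,y)$.

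Let $y=z+j\tau$ be such a point, with $z\in(0,u_2)$ and $\beta_j'(z)>0$. Choose $\rho$ with $2E_\rho'(y)<g'(\tau)$, and let $(q_0,\dots,q_d)=\nabla h_\rho(\ell)$. By \eqref{pure} and \eqref{move}, for small $r>0$,
\[
h_\rho(\ell+re_j)-h_\rho(\ell)\ge H([X_j(c_\rho)]_{z+r}|B_z)=\beta_j(z+r)-\beta_j(z).
\]
So $q_j>0$. Suppose that $q_{i+1}>0$, and fix $0<\e<1$. For small $r$, Lemma \ref{kauf} applies to the indices $i<i+1$, with $\tau'=\tau+r$, $y'=y+2r$, and the precisions $\ell_{i+1}+\e r$ and $\ell_i+(1+\e)r$. Dividing by $r$ and letting $r\to0$ gives $g'(\tau)\le(1+\e)q_i+2E_\rho'(y)$. By descending induction,
\begin{equation}\label{grad}
q_i\ge g'(\tau)-2E_\rho'(y)>0\qquad(0\le i<j).
\end{equation}

\emph{Step 3: the order is less than $n$.} Suppose that $j\ge n$. Since $\cF$ has dimension $n$, the point $a=(X_i(c_\rho))_{i\le n}$ is a zero of a nonzero polynomial $\Phi$ of standard degree, definable from $c_\rho$. Choose $\xi\in\R^{d+1}$ with rationally independent entries, then a small $\e>0$, and then a small $r>0$. Put $x=\ell+r\xi$. Whenever $x_i\le v(\zeta_i)\le x_i+\e r$ for all $i\le n$, the nonzero monomials of $\Phi(a+\zeta)$, as a polynomial in $\zeta$, have distinct valuations. So $\Phi(a+\zeta)\ne0$ for such $\zeta$.

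Take an independent copy $\tilde X$ over $D_\rho$ and the $[X_i(c_\rho)]_{x_i}$, with $\tilde y_*\ge y_*$. Put $\zeta_i=(\tilde X-X)_i(c_\rho)$. Then $v(\zeta_i)\ge x_i$. Since $q_i>0$ for $i\le n$, we have $h_\rho(x+\e re_i)>h_\rho(x)$, so independence gives $v(\zeta_i)<x_i+\e r$. But $\Phi(a+\zeta)=0$ by conjugacy, a contradiction.

By Theorem \ref{charts} there is a regular chart before $\tau_1$ on which $g$ is not constant. Its order $j$ satisfies $k\le j<n$.

\emph{Step 4: integration.} Keep the notation of Step 2, and let $\tau'=\tau+r$. Put $x=(z+(j-i)\tau)_{i\le m}$ and $x'=(z+(j-i)\tau')_{i\le m}$. Let $x''$ be $x$ with its last entry replaced by $x_m'$. Since $j\ge m$, we have $x\le x''\le x'$, and $(x'',x')$ is a low step at time $\tau'$. By Step 1,
\begin{align*}
\Sigma(\tau',z+j\tau')-\Sigma(\tau,z+j\tau)&\ge H\big(Q(\tau';x')\,\big|\,Q(\tau';x''),D_\rho\big)\\
&=r\sum_{i<m}(j-i)q_i+o(r).
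\end{align*}
Insert \eqref{grad} and let $\rho\downarrow\tau$ along a suitable sequence. By Fubini's theorem, for almost every $z$ with $\beta_j'(z)>0$, the monotone function $\tau\mapsto\Sigma(\tau,z+j\tau)$ has derivative at least $(w_j-1)g'(\tau)$ almost everywhere. Since $\beta_j$ is Lipschitz and vanishes exactly at $0$, there are such $z>0$ arbitrarily close to $0$.

Let $\tau_a<\tau_b$ be times of the chart, and let $y\in\Gamma\setminus\cE(\tau_b)$. As $\beta_j$ is continuous at $0$, one of these $z$ has $z+j\tau_b\le y$. Since $g$ is Lipschitz,
\[
\Sigma(\tau_b,y)\ge\Sigma(\tau_a,z+j\tau_a)+(w_j-1)(g(\tau_b)-g(\tau_a)).
\]
Here $z+j\tau_a\notin\cE(\tau_a)$. So $\Sigma^*-(w_j-1)g$ is nondecreasing on the chart. Every regular chart before $\tau_1$ has $j\ge k$. Theorem \ref{charts} and the monotonicity of $\Sigma^*$ now give $\Sigma^*(\tau_1)\ge(w_k-1)g(\tau_1)$, and \eqref{gain} completes the proof.
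\end{proof}

\subsection{Proof of Theorem \ref{charts}}

We use two results on finite subsets of a torsion-free abelian group; see \cite{Ru} and \cite[Chapters 2, 5, 6]{TV}. The Pl\"unnecke--Ruzsa inequality says that $|U+V|\le K|U|$ implies $|aV-bV|\le K^{a+b}|U|$. Ruzsa's form of Freiman's theorem says that if $|V+V|\le K|V|$, then $2V-2V$ contains a generalized arithmetic progression $\Pi$ of rank $O_K(1)$ such that $O_K(1)$ translates of $\Pi-\Pi$ cover $V$.

\begin{proof}[Proof of Theorem \ref{charts}]
\emph{Step 1: one coefficient dominates.} The order changes at most $d$ times. By Lemma \ref{dense}, it is enough to consider times $\tau_a<\tau_b<\tau_c<\tau_e\le\tau_1$ with strictly increasing values of $g$ and a common order $j$. We must cover all but $\e$ of the increase of $g$ on $J=[\tau_b,\tau_c]$ by regular charts.

Let $W=\min\{\tau_b-\tau_a,\tau_e-\tau_c\}$. Lemma \ref{narrow}, applied to the shorter of these two margins, gives $z_0\in\cZ_j$ with $z_0+W\notin\cZ_j$. For $\tau\in J$ and $i\ne j$ we have $\cZ_j+j\tau+W\subset\cZ_i+i\tau$. This follows from the order at $\tau_a$ if $i>j$, and from the order at $\tau_e$ if $i<j$. So for times $\tau\in J$ and $z\le z_0+W$, the relation \eqref{pure} holds and
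\begin{equation}\label{beta}
H(Q(\tau,z+j\tau)|B)=\beta_j(z).
\end{equation}
Put $b(z)=\beta_j(\min\{z,z_0+W\})$. Let $b_*(\sigma)$ and $g_*(\sigma)$ be the suprema of the increments of $b$ and of $g|_J$ over intervals of length at most $\sigma$. We only use scales $0<\sigma\lesssim\tau_1$. Constants below may depend on $J$ and $b$, but not on $\sigma$.

\emph{Step 2: if $b$ is concentrated, then so is $g$.} Suppose that $u=b(z+\sigma)-b(z)>0$. Let $\rho_0<\dots<\rho_K$ be $\sigma$-separated times in $J$ with strictly increasing values of $g$. We show that $K\lesssim1/u$.

Put $Q_l=Q(\rho_l,z+j\rho_l)$ and $C_l=(Q_0,\dots,Q_l)$. All of these are determined by $B_z$. For $1\le l\le K-2$, take an independent copy of $(B_z,Q_{l+2})$ over $(X,C_l)$ with $\tilde z+\tilde\sigma\ge z+\sigma$. Let $\tilde c$ be the centre of the disc of $\tilde Q_{l+2}$, and let $\omega=v(\theta-\tilde c)$. The tuple $(X,C_l)$ determines neither $D_{\rho_{l+1}}$ nor its copy. So independence gives
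\[
\rho_l\le\omega<\min\{\rho_{l+1},\tilde\rho_{l+1}\}.
\]
Hence $Q_{l+2}$ and $\tilde Q_{l+2}$ give $X_{j-1}$ at $\theta$ and at $\tilde c$ to precision $z+\sigma+\omega$, once $\theta$ is known. Subtract a representative of $Q_{l-1}$ and form the difference quotient. The Taylor error has valuation at least $z+\omega-\rho_{l-1}\ge z+\sigma$. So $(B_z,\tilde Q_{l+2})$ determines $[X_j(\theta)]_{z+\sigma}$, and
\[
u\le I(X;\tilde Q_{l+2}|B_z)\le I(X,B_z;\tilde Q_{l+2}|C_l)=I(X;Q_{l+2}|C_l)\le H(X|C_l)-H(X|C_{l+2}).
\]
Summing over $l$ gives $K\lesssim1/u$.

Now take times in $J$ with very small positive increments of $g$, and select a $\sigma$-separated subsequence greedily. We conclude that all but an arbitrarily small part of the increase of $g|_J$ takes place on $O(1/b_*(\sigma))$ intervals of length $\sigma$.

Suppose that $g_*(\sigma)>0$, and fix a lift of $\sigma$ to ${}^*\R$. Let $P_\sigma\subset{}^*\mathbb Z$ be the set of $a$ such that $b$ is not constant on $[a\sigma,(a+1)\sigma]$. By Lemma \ref{narrow} and \eqref{beta}, these intervals carry $b$, and $|P_\sigma|\lesssim1/g_*(\sigma)$. Thus $b_*(\sigma)\gtrsim1/|P_\sigma|$, while the previous paragraph gives $g_*(\sigma)\gtrsim b_*(\sigma)$. Therefore
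\begin{equation}\label{same}
g_*(\sigma)\sim b_*(\sigma)\sim1/|P_\sigma|.
\end{equation}
Let $T_\sigma$ index the intervals of the same grid on which $g|_J$ increases by at least $c\,g_*(\sigma)$. For a small constant $c$, the same estimates give $|T_\sigma|\sim|P_\sigma|$.

\emph{Step 3: a small sumset.} We claim that
\begin{equation}\label{sumset}
|\{a+ja':a\in P_\sigma,\ a'\in T_\sigma\}|\lesssim|P_\sigma|.
\end{equation}
In each interval indexed by $T_\sigma$, choose times $\tau<\tau'$ in $J$ with $g(\tau')-g(\tau)\gtrsim1/|P_\sigma|$. List all these times as $\rho_0<\dots<\rho_{K-1}$. Let $\rho_K$ be a large standard multiple of $\tau_1$, which is again a time. Write $D_l=D_{\rho_l}$ and $Q_l(y)=Q(\rho_l,y)$. The function
\[
\nu(y)=\sum_{l<K}H(D_{l+1}|Q_l(y))+H(X|Q_K(y))
\]
takes values in $[0,H(p)+H(X)]$. For $y<y'$,
\begin{equation}\label{drop}
\nu(y)-\nu(y')=\sum_{l<K}I\big(Q_l(y');D_{l+1}\,\big|\,Q_l(y)\big)+H\big(Q_K(y')\,\big|\,Q_K(y)\big).
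\end{equation}

Let $\mu_l=H(Q_l(y')\,|\,Q_l(y),R_1(\rho_l,y'-\rho_l))$. This is the entropy of the constant coefficient alone between the precisions $y$ and $y'$. Conditioning it on $D_{l+1}$ costs at most the $l$-th term of \eqref{drop}. After that we may move the centre to $c_{\rho_{l+1}}$, and \eqref{nest} bounds what remains by $\mu_{l+1}$. Also, $\mu_K$ is at most the last term of \eqref{drop}. Hence
\begin{equation}\label{static}
\mu_l\le\nu(y)-\nu(y')\qquad\text{for every }l.
\end{equation}

Fix $a\in P_\sigma$ and $a'\in T_\sigma$, and let $\tau<\tau'$ be the times chosen for $a'$. Put
\[
z=a\sigma,\qquad y=z+j\tau,\qquad y'=y+(d+1)\sigma,\qquad y''=y+(d+1)^2\sigma.
\]
Let $\rho=\rho_{l_0}$ be the first listed time that is at least $\tau+(d+1)\sigma$. We apply Lemma \ref{kauf} to the indices $0<j$, with precision $z+\sigma$ for the $j$-th coefficient. By \eqref{pure} and \eqref{move}, $B_z$ determines $T$ but not $[X_j(c_\rho)]_{z+\sigma}$. So the hypothesis of the lemma holds.

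The first term in its conclusion is at most $\mu_{l_0}$, since $(Q(\tau,y),D_\rho)$ determines $Q(\rho,y)$ and $R_1(\rho,y'-\rho)$. The second term equals
\[
\sum_{\tau\le\rho_l<\rho}I\big(Q(\tau,y');D_{l+1}\,\big|\,Q(\tau,y),D_l\big).
\]
For these $l$, \eqref{nest} gives $Q_l(y)\preceq(Q(\tau,y),D_l)\preceq(Q(\tau,y'),D_l)\preceq Q_l(y'')$. So the second term is at most $\nu(y)-\nu(y'')$, by \eqref{drop}. Together with \eqref{static}, this shows that $\nu$ drops by $\gtrsim1/|P_\sigma|$ within $O(\sigma)$ of $(a+ja')\sigma$. Since $\nu$ is monotone and bounded, \eqref{sumset} follows.

By the Pl\"unnecke--Ruzsa inequality, we conclude that
\begin{equation}\label{doubling}
|2P_\sigma-2P_\sigma|\lesssim|P_\sigma|\qquad\text{whenever }g_*(\sigma)>0.
\end{equation}

\emph{Step 4: a unit of scale.} Divide $J$ by times with small positive increments of $g$, and let $\sigma$ be the shortest step. Then $g_*(\sigma)$ is small and positive. So there is a sequence $\sigma_s$ with $|P_{\sigma_s}|\to\infty$. Freiman's theorem gives progressions
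\[
\Pi_s=\Big\{a_0+\sum_il_ia_i:0\le l_i\le L_i\Big\}\subset2P_{\sigma_s}-2P_{\sigma_s}
\]
of bounded rank, with nonzero steps $a_i$. Pass to a subsequence along which the rank is constant and each $L_i$ is bounded or tends to infinity. At least one tends to infinity. Let $\Lambda_s$ be the maximum of $\sigma_sL_i|a_i|$ over the $i$ with $L_i\to\infty$.

The set $\sigma_sP_{\sigma_s}$ lies in $O(1)$ intervals of length $\Lambda_s$. So $g_*(\Lambda_s)\gtrsim1$, by \eqref{same}. On the other hand, fix a standard integer $K$. For large $s$ we have $\sigma:=\Lambda_s/K\ge\sigma_s$, and $\sigma_s\Pi_s$ meets at least $K$ grid intervals of length $\sigma$. This set lies within $O(\sigma)$ of $\sigma(2P_\sigma-2P_\sigma)$. By \eqref{doubling} and \eqref{same}, $g_*(\Lambda_s/K)\lesssim1/K$.

Comparing these two estimates, we find $K_0$ and $s_0$ such that $\Lambda_0:=\Lambda_{s_0}/K_0$ has $0<g_*(\Lambda_0)<g_*(\Lambda_s)$ for all $s$. Then $\Lambda_0<\Lambda_s$ for all $s$. Hence, for every standard $K$,
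\begin{equation}\label{lip}
b_*(\Lambda_0/K)\sim g_*(\Lambda_0/K)\lesssim1/K.
\end{equation}

\emph{Step 5: the charts.} By Step 2, all but an arbitrarily small part of the increase of $g|_J$ takes place on finitely many grid intervals of length $\Lambda_0$. In each of them choose times $\tau_*'<\tau_*<\tau_{**}$ in $J$ with strictly increasing values of $g$, such that $[\tau_*,\tau_{**}]$ accounts for nearly all of the increase on that interval. By \eqref{lip}, $\Lambda=\tau_*-\tau_*'$ is comparable to $\Lambda_0$. For real $u>0$, the scale $\tau_*+u\Lambda$ is a time, with radius $r_{\tau_*}(r_{\tau_*}/r_{\tau_*'})^u$. Let $u_1$ be the standard part of $(\tau_{**}-\tau_*)/\Lambda$. By \eqref{lip}, the times with $0<u<u_1$ form a chart on which $g$ increases by $g(\tau_{**})-g(\tau_*)$.

Finally, let $z_1=\Lambda_0\min P_{\Lambda_0}$, so that $b(z_1)=0$. The real function $u\mapsto b(z_1+u\Lambda)$ is Lipschitz and not identically zero. Let $u_0$ be its last zero and put $z_*=z_1+u_0\Lambda$. Since $b(z_0+W)>0$, we have $z_*+u_2\Lambda\le z_0+W$ for some real $u_2>0$. By Step 1, the chart is regular.
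\end{proof}

\end{document}
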